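\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsfonts,amssymb,amstext}

\def\h{\mathbb{H}}
\def\r{\mathbb{R}}
\def\s{\mathbb{S}}
\def\I{\mathcal{I}}
\def\cH{\mathcal{H}}
\def\cV{\mathcal{V}}
\def\cS{\mathcal{S}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\Lie{\mathcal{L}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\LARGE Stability and rotational symmetry of constant mean curvature hypersurfaces in warped products}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.6cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We consider compact immersed hypersurfaces of constant mean curvature (CMC), closed or with capillary boundary, in a warped product $B\times_f M$ with arbitrary base and warping function. For $M=\r^n,\s^n$ or $\h^n$ and $1\le k\le n-2$, we prove that Morse index at most $k$ forces invariance under a group $O(n-k+1)$. In particular, for $n\ge3$, every stable hypersurface is rotationally invariant, with no assumption on its topology, its embeddedness or its contact angles. This last statement also holds when $M$ is a complex, quaternionic or octonionic hyperbolic space. We deduce that, for $n\geq3$, a stable capillary hypersurface in a slab of $\r^{n+1}$ is a spherical cap or an embedded piece of a Delaunay hypersurface, and that a closed stable CMC hypersurface in $\s^n\times\r$ is a slice or a rotational sphere. Finally, if $M$ is a rank one symmetric space of noncompact type and dimension at least 3, the closed stable CMC hypersurfaces in $M\times\r$ are exactly the rotational spheres.

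\vspace*{0.2cm}
\noindent{\bf Keywords}\hspace*{0.1cm} constant mean curvature, capillary hypersurfaces, stability, Morse index, rotational symmetry.

\vspace*{0.2cm}
\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm} 53A10, 53C42, 49Q10, 76B45.}
\end{quote}

\section{Introduction}

Closed hypersurfaces of constant mean curvature (CMC) are the critical points of area under a volume constraint. Capillary hypersurfaces, whose boundary meets a given support at a constant angle, solve the same problem with a wetting energy added. Such a hypersurface is stable if the second variation is nonnegative under the constraint. In an ambient space with many isometries, minimizers are often shown to be symmetric by symmetrization, and embedded critical points by Alexandrov reflection. Neither method applies to an immersed hypersurface which is merely stable. A basic question is whether stability by itself forces symmetry.

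The answer is yes in several cases where the solutions are umbilical: closed hypersurfaces in space forms (Barbosa, do Carmo and Eschenburg \cite{BC,BCE}), and capillary hypersurfaces in balls (Wang and Xia \cite{WX}) and in half-spaces (Souam \cite{S3}). In slabs and product spaces the solutions are no longer umbilical, and the results have been partial. Liquid bridges between parallel planes were studied by Athanassenas \cite{At} and Vogel \cite{Vo}, and the isoperimetric problem in slabs by Pedrosa and Ritor\'e \cite{PR}. Ainouz and Souam \cite{AS}, in Euclidean space, and Souam \cite{S2}, over $\r^n$, $\h^n$ and hemispheres, proved that a stable hypersurface in a slab is rotational if the contact angle is $\pi/2$ and each boundary component is embedded. For other angles they obtained this conclusion for surfaces of genus zero, and in \cite{S2} the slab is any warped product $[0,l]\times_f M$ with $M=\r^2,\h^2$ or $\s^2$. Closed stable surfaces in $\s^2\times\r$ were classified in \cite{S1}, and those of the Heisenberg space by Espinar and Mira \cite{EM}. In $\h^n\times\r$ and $\s^n\times\r$, de Lima, Elbert and Nelli \cite{LEN} studied the stability of the rotational spheres.

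In this paper we answer the question in every warped product $B\times_f M$ whose fiber $M$ has dimension $n\ge3$ and is $\r^n$, $\s^n$ or a rank one symmetric space of noncompact type. The base $B$ and the function $f$ are arbitrary. Our main result (Theorem \ref{thm:main}) implies that {\it every compact stable CMC immersion, closed or capillary, is rotationally invariant}. For fibers of constant curvature it says more: {\it if the Morse index is at most $k$, with $1\le k\le n-2$, the hypersurface is invariant under a group $O(n-k+1)$}. This group cannot be enlarged (Remark \ref{rem:sharp}).

In Section \ref{sec:slabs} we show that, when $B$ is an interval, a connected stable hypersurface is moreover embedded (Theorem \ref{thm:graph}). Thus, for $n\geq3$, the stable capillary hypersurfaces in a slab of $\r^{n+1}$ are spherical caps or pieces of Delaunay hypersurfaces, for all contact angles (Corollary \ref{cor:slab}). In these dimensions this also settles a problem raised in \cite{S3}, on hypersurfaces supported by one hyperplane with different angles along different boundary components. In Section \ref{sec:closed} we prove that a closed stable CMC hypersurface in $M\times\r$ is a slice or a rotational sphere, and that all rotational spheres are stable when $M$ is a hyperbolic space (Theorem \ref{thm:closed}).

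The proof of the main theorem has two steps. To each possible axis we attach test functions which vanish exactly when the hypersurface is symmetric about that axis, and we show that otherwise the index form has negative trace on them. A topological argument then gives an axis for which all these functions are orthogonal to the unstable directions.

Taking a trace over conformal fields of a sphere is an idea of Lawson and Simons \cite{LS} and Xin \cite{Xi}, and balancing test functions goes back to Hersch \cite{He}. Kalaj's proof \cite{Ka} of the Gromov--Ros conjecture, on the isoperimetric problem in rank one spaces, also relies on a trace computed at a well chosen center. We claim nothing new for stable hypersurfaces when $B$ is a point, which is the setting of \cite{BCE} and \cite{Ka}. The group $O(n-k+1)$ is the one found by White and Hutchings \cite{Hu}, by cutting and reflecting, for {\it minimizers} with $k$ volume constraints. Our theorem is a counterpart of their result for critical points. Fibers of dimension $2$ are not covered, because the trace then has the wrong sign. We do not remove the genus assumption of \cite{S2} in that case.

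\section{Preliminaries}\label{sec:prelim}

Throughout the paper $(M,g)$ has dimension $n\ge3$ and is of one of two types:
\begin{itemize}
\item[(a)] $\r^n$, the unit sphere $\s^n$, or the real hyperbolic space $\h^n$ of curvature $-1$;
\item[(b)] a complex or quaternionic hyperbolic space, or the octonionic hyperbolic plane, with sectional curvatures filling the interval $[-4,-1]$.
\end{itemize}
Let $B$ be a Riemannian manifold without boundary, possibly incomplete or reduced to a point, and let $f$ be a smooth positive function on $B$. We write $W=B\times_fM$ for $B\times M$ with the metric $g_B+f^2g$. Isometries and vector fields of $M$ are extended trivially to $W$, and the extension of an isometry is an isometry. We fix a two-sided embedded hypersurface $\Gamma\subset B$, possibly empty, and call $\cS=\Gamma\times M$ the support. A slab $[0,l]\times_fM$ corresponds to $\Gamma=\{0,l\}$ in an open interval $B$.

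Let $\Sigma$ be a compact manifold with boundary components $\gamma_i$, possibly none. A two-sided immersion $\psi:\Sigma\to W$ of codimension one, with unit normal $N$, is {\it capillary} if its mean curvature $H$ is constant and it meets $\cS$ along each $\gamma_i$ at a constant angle $\theta_i\in(0,\pi)$. Closed CMC hypersurfaces are included in this definition. We do not require $\psi(\Sigma)$ to stay on one side of $\cS$. Let $\nu$ be the exterior conormal of $\partial\Sigma$ in $\Sigma$, and $\bar\nu$ the unit normal of $\partial\Sigma$ in $\cS$ which makes the angle $\theta_i$ with $\nu$. The index form is
\[
\I(u,u)=\int_\Sigma\left(|\nabla u|^2-(|\sigma|^2+\mathrm{Ric}(N))u^2\right)-\int_{\partial\Sigma}q\,u^2,\qquad u\in H^1(\Sigma),
\]
where $\sigma$ is the second fundamental form of $\psi$, $q=\mathrm{II}(\bar\nu,\bar\nu)/\sin\theta_i+\cot\theta_i\,\sigma(\nu,\nu)$, and $\mathrm{II}$ is the second fundamental form of $\cS$, with the sign conventions of \cite{AS,S2}. The {\it index} of $\psi$ is the number of negative eigenvalues, with multiplicity, of the problem
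\[
Lu+\lambda u=0\ \text{ on }\Sigma,\qquad \frac{\partial u}{\partial\nu}=qu\ \text{ on }\partial\Sigma,\qquad L=\Delta+|\sigma|^2+\mathrm{Ric}(N).
\]
The immersion is {\it stable} if $\I(u,u)\ge0$ whenever $\int_\Sigma u=0$. A stable immersion has index at most one. If $Y$ is a Killing field of $M$, then $\langle Y,N\rangle$ solves the problem above with $\lambda=0$.

Consider a variation $\psi_t$ of $\psi$ which keeps the boundary on $\cS$. Let $A(t)$ be its area, and define the volume and the wetted areas, up to constants, by
\[
V'(t)=\int_\Sigma\langle\dot\psi_t,N_t\rangle\,dA_t,\qquad S_i'(t)=\int_{\gamma_i}\langle\dot\psi_t,\bar\nu_t\rangle\,ds_t .
\]
Put $J=A-\sum_i\cos\theta_i\,S_i+(\dim\Sigma)HV$. The first and second variation formulas (see \cite{BCE,RS,AS}) state that, for every such variation,
\begin{equation}\label{variation}
J'(0)=0,\qquad J''(0)=\I(u,u),\qquad\text{where } u=\langle\dot\psi_0,N\rangle .
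\end{equation}

We decompose the normal as
\[
N=N_B+f^{-1}\xi,\qquad N_B\in TB,\quad\xi\in TM,
\]
so that $|N_B|^2+|\xi|_g^2=1$. Let $G$ be the metric induced by $g$ on $T^*M$. We identify $\xi$ with a covector by means of $g$. The next formula is the reason for the generality of our results: none of $f$, $H$, $\theta_i$ or the curvature of $B$ appears in its integrand.

\begin{lemma}\label{lem:flow}
Let $X$ be a smooth vector field on $M$. Set $w=\langle X,N\rangle$, $\delta=\dv_g X$ and
\[
Q_1=\tfrac12(\Lie_XG)(\xi,\xi),\qquad Q_2=\tfrac12(\Lie_X\Lie_XG)(\xi,\xi),
\]
where $\Lie$ is the Lie derivative. Then
\begin{equation}\label{flow}
\I(w,w)=\int_\Sigma\Big(Q_2+\delta\,Q_1+g(X,\xi)\,d\delta(\xi)-Q_1^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi_t$ be the local flow of $X$ and let $\psi_t=\phi_t\circ\psi$. This variation keeps the boundary on $\cS$. The Jacobian $j_t$ of $\phi_t$ on $M$ is also its Jacobian on $W$ and on $\cS$. It satisfies $j_0'=\delta$ and $j_0''=\delta^2+X\delta$. Since $X$ is invariant under its own flow,
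\[
V'(t)=\int_\Sigma j_t\langle X,N\rangle,\qquad S_i'(t)=\int_{\gamma_i}j_t\langle X,\bar\nu\rangle .
\]
So $V''(0)$ and $S_i''(0)$ are the first variations of $V$ and $S_i$ in the direction of the field $\delta X$. The first variation of $J$ in that direction is zero, and \eqref{variation} gives
\[
\I(w,w)=A''(0)-\int_\Sigma\dv_\Sigma(\delta X).
\]
The area element of $\psi_t$ is $j_t\Psi_t$ times that of $\psi$, where $\Psi_t^2=|N_B|^2+(\phi_t^*G)(\xi,\xi)$. We have $\Psi_0=1$, $\Psi_0'=Q_1$ and $\Psi_0''=Q_2-Q_1^2$. Therefore
\[
A''(0)=\int_\Sigma\left(\delta^2+X\delta+2\delta Q_1+Q_2-Q_1^2\right).
\]
Also $\dv_\Sigma X=(j_t\Psi_t)'|_{t=0}=\delta+Q_1$, so that
\[
\dv_\Sigma(\delta X)=\delta(\delta+Q_1)+X\delta-\langle X,N\rangle\,d\delta(N).
\]
Finally $\langle X,N\rangle\,d\delta(N)=g(X,\xi)\,d\delta(\xi)$, and \eqref{flow} follows by subtraction.
\end{proof}

\section{Test functions attached to an axis}\label{sec:test}

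Fix an integer $k$, with $1\le k\le n-2$ in case (a) and $k=1$ in case (b). Put $d=n-k\ge2$. An {\it axis} is a complete totally geodesic submanifold $P\subset M$ of dimension $k-1$. For $M=\s^n$ this means the intersection of $\s^n$ with a $k$-dimensional subspace of $\r^{n+1}$, which is a pair of antipodal points if $k=1$.

Let $E_P$ be the normal space of $P$, of dimension $d+1$. For the sphere it is the orthogonal complement of $P$ in $\r^{n+1}$. In the other cases the normal spaces along $P$ are identified by parallel transport. Let $\s^d$ be the unit sphere of $E_P$, let $r$ be the distance to $P$, and let $\omega:M\setminus P\to\s^d$ be the direction in which a point is seen from $P$. Then $M\setminus P=U\times\s^d$ for a $k$-dimensional manifold $U$, and
\begin{equation}\label{metric}
g=g_U+s_1^2\,g_1+s_2^2\,g_2 .
\end{equation}
Here $g_1$ and $g_2$ are the parts of the round metric along two orthogonal distributions $T\s^d=\cH\oplus\cV$, of ranks $m_1$ and $m_2$, described as follows.

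In case (a), $\cV=0$, all terms containing $s_2$ are to be omitted, and $s_1$ equals $r$, $\sin r$ or $\sinh r$.

In case (b), $\cV$ is tangent to the Hopf fibration of $\s^d$. This is a Riemannian submersion whose fibers are the great spheres cut out by the complex, quaternionic or octonionic lines. We have $m_2\in\{1,3,7\}$, $m_1\ge2$, $s_1=\sinh r$ and $s_2=\sinh r\cosh r$.

We put $h=m_1+2m_2$. Thus $h=d\ge2$ in case (a) and $h\ge4$ in case (b). The identity component $K_P$ of the group of isometries fixing $P$ pointwise has the spheres $\{*\}\times\s^d$ as its orbits in $M\setminus P$. We denote by $\eta$ the component of $\xi$ tangent to these orbits.

For $a\in E_P$ let $\omega_a=\langle a,\omega\rangle$. Let $a_1\in\cH$ and $a_2\in\cV$ be the components of the gradient $a-\omega_a\omega$ of this function on $\s^d$. Define
\[
X_a=a_1+2a_2 .
\]
We regard $X_a$ as a vector field on $U\times\s^d$ and extend it by zero on $P$. In normal coordinates around $P$ it is homogeneous of degree one in the normal variable, so it is locally Lipschitz on $M$. Our test functions are
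\[
w_a=\langle X_a,N\rangle\in H^1(\Sigma),\qquad a\in E_P .
\]

\begin{proposition}\label{prop:trace}
Let $\psi:\Sigma\to W$ be a capillary immersion.

(i) For every axis $P$ and every orthonormal basis $\{a\}$ of $E_P$,
\[
\sum_a\I(w_a,w_a)\le-\int_\Sigma|\eta|^4 .
\]

(ii) Suppose $M$ is noncompact and fix $o\in M$. There is $R>0$ such that, for every axis $P$ at distance $R$ from $o$, the vector $a=\omega(o)$ satisfies $\I(w_a,w_a)<0$.
\end{proposition}

\begin{proof}
The field $X=X_a$ is not smooth along $P$, so we first check that \eqref{flow} still holds for it. Near $P$ one has $|X|\le Cr$, $|\nabla X|\le C$ and $|\nabla^2X|\le C/r$. Let $\chi$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and apply Lemma \ref{lem:flow} to $\chi(r/\varepsilon)X$. The integrands in \eqref{flow} are bounded uniformly in $\varepsilon$, and so are the gradients of the test functions. The set $\psi^{-1}(B\times P)$ has measure zero, because $B\times P$ has codimension at least $3$ in $W$. Letting $\varepsilon\to0$, we obtain by dominated convergence
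\[
\I(w_a,w_a)=\int_\Sigma\cE_a,
\]
where $\cE_a$ is the integrand of \eqref{flow} for $X_a$, defined away from $P$.

We now compute $\cE_a$. On the round sphere, the gradient of $\omega_a$ satisfies $\nabla_Z(a_1+a_2)=-\omega_aZ$ for every tangent vector $Z$. In case (b) let $A$ be the O'Neill tensor \cite{ON} of the Hopf fibration, and in case (a) put $A=0$. For $Y,Y'\in\cH$ and $Z\in\cV$, the operator $A_Y$ is skew-symmetric and exchanges $\cH$ and $\cV$. Moreover $A_YY'=-A_{Y'}Y$ and $|A_YZ|=|Y||Z|$. Since the fibers are totally geodesic, $\nabla_Z$ preserves both distributions. Separating horizontal and vertical parts, we get
\[
\nabla_ZX=-2\omega_aZ,\qquad \nabla_YX=-\omega_aY+A_Ya_2+A_{a_1}Y .
\]
It follows that $[X,Y]$ is horizontal for every horizontal field $Y$, and that the horizontal part of $[X,Z]$ is $A_{a_1}Z$ for every vertical field $Z$. Note also that $Y\mapsto A_Ya_2$ is skew-symmetric on $\cH$.

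Take local orthonormal frames $Y_i$ of $\cH$ and $Z_j$ of $\cV$, and set $G_1=\sum Y_i\cdot Y_i$ and $G_2=\sum Z_j\cdot Z_j$, where the dot is the symmetric product. The formulas above give
\[
\delta=-h\,\omega_a,\qquad \Lie_XG_1=2\omega_aG_1,\qquad \Lie_XG_2=4\omega_aG_2+2\sum_j(A_{a_1}Z_j)\cdot Z_j .
\]
Write $\tau=X\omega_a=|a_1|^2+2|a_2|^2$ and differentiate again:
\[
\tfrac12\Lie_X^2G_1=(\tau+2\omega_a^2)G_1,\qquad
\tfrac12\Lie_X^2G_2=(2\tau+8\omega_a^2)G_2+\sum_j(A_{a_1}Z_j)\cdot(A_{a_1}Z_j)+\beta_a .
\]
Here $\beta_a$ is a smooth tensor on $\s^d$, quadratic in $a$, which is a sum of products of a horizontal vector and a vertical vector.

Define $\xi_1\in\cH$ and $\xi_2\in\cV$ by $g(\xi,Y)=s_1\langle\xi_1,Y\rangle$ and $g(\xi,Z)=s_2\langle\xi_2,Z\rangle$, the brackets denoting the round metric. Then $|\eta|^2=|\xi_1|^2+|\xi_2|^2$. Put $T=|\xi_1|^2+2|\xi_2|^2$. By \eqref{metric}, $G=G_U+s_1^{-2}G_1+s_2^{-2}G_2$, and $X$ preserves $G_U$, $s_1$ and $s_2$. Hence
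\begin{equation}\label{terms}
\begin{aligned}
Q_1&=\omega_aT+\frac{s_1}{s_2}\langle A_{a_1}\xi_2,\xi_1\rangle,\\
Q_2&=(\tau+2\omega_a^2)|\xi_1|^2+(2\tau+8\omega_a^2)|\xi_2|^2+\frac{s_1^2}{s_2^2}|A_{a_1}\xi_1|^2+\frac{s_1}{s_2}\beta_a(\xi_1,\xi_2),\\
g(X,\xi)\,d\delta(\xi)&=-h\big(s_1\langle a,\xi_1\rangle+2s_2\langle a,\xi_2\rangle\big)\Big(\frac{\langle a,\xi_1\rangle}{s_1}+\frac{\langle a,\xi_2\rangle}{s_2}\Big).
\end{aligned}
\end{equation}

$(i)$ Since $\cE_a$ is quadratic in $a$, the sum $\sum_a\cE_a$ at a given point can be computed in the basis $\{\omega,Y_i,Z_j\}$. We have $\sum_a\omega_a^2=1$, $\sum_a\tau=h$, and
\[
\sum_a|A_{a_1}\xi_1|^2=\sum_i|A_{\xi_1}Y_i|^2=\sum_j|A_{\xi_1}Z_j|^2=m_2|\xi_1|^2 .
\]
The tensor $\sum_a\beta_a$ is invariant under the isometries of $\s^d$ which preserve the Hopf fibration. One of them is the reflection in the line through $\omega$, which fixes $\omega$ and acts as $1$ on $\cV_\omega$ and as $-1$ on $\cH_\omega$. So $\sum_a\beta_a=0$. As $s_1\le s_2$, we obtain from \eqref{terms}
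\begin{gather*}
\sum_aQ_2\le(h+2+m_2)|\xi_1|^2+(2h+8)|\xi_2|^2,\qquad \sum_aQ_1^2\ge T^2,\\
\sum_a\delta\,Q_1=\sum_ag(X_a,\xi)\,d\delta(\xi)=-hT .
\end{gather*}
Using $h-m_2=d$, we conclude that
\begin{equation}\label{trace}
\sum_a\cE_a\le-(d-2)|\xi_1|^2-2(h-4)|\xi_2|^2-T^2\le-|\eta|^4 .
\end{equation}
The last inequality holds because $d\ge2$, and because $h\geq4$ whenever $\xi_2$ is present.

$(ii)$ Choose $R_0$ so that the projection of $\psi(\Sigma)$ to $M$ lies in the ball of radius $R_0$ about $o$. Let $P$ be at distance $R>R_0+1$ from $o$. Since $|d\omega|\le1/s_1$, we have on $\Sigma$
\[
|\omega-a|\le\varepsilon_R:=R_0/s_1(R-R_0).
\]
In particular $|a_1|$, $|a_2|$ and $|\omega_a-1|$ are at most $\varepsilon_R$, which tends to $0$ as $R\to\infty$. In case (b), $s_1/s_2$ and $\varepsilon_R^2\,s_2/s_1$ also tend to $0$. So \eqref{terms} gives, uniformly in $P$ and on $\Sigma$,
\[
\cE_a=-(h-2)|\xi_1|^2-2(h-4)|\xi_2|^2-T^2+o(1)\le-|\eta|^4+o(1).
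\]
It remains to bound $\int_\Sigma|\eta|^4$ from below, independently of $P$, for $R$ large.

Take a unit vector $b\in E_P$ orthogonal to $a$, and a point $x\in\Sigma$ where $\omega_b$ attains its maximum. The gradient of $\omega_b$ in $W$ is tangent to the orbits of $K_P$, and it is nonzero at $\psi(x)$ because $\omega$ is close to $a$. If $x$ is an interior point, this gradient is parallel to $N$, so $|\eta|(x)=1$. If $x\in\gamma_i$, the gradient is tangent to $\cS$ and normal to $\gamma_i$. It is then parallel to $\bar\nu$, so $|\eta|(x)\ge|\langle N,\bar\nu\rangle|=\sin\theta_i$.

On the other hand, the orthogonal projection of $TM$ onto the tangent spaces of the orbits has bounded covariant derivative on $\{r\ge1\}$. Indeed, this derivative is controlled by $|\nabla\log s_1|$ in case (a) and by the Hessian of $r$ in case (b). So the functions $|\eta|^2$ are Lipschitz on $\Sigma$ with a constant independent of $P$. This gives the required lower bound.
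\end{proof}

\section{Capillary hypersurfaces of low index in warped products}\label{sec:main}

To choose the axis we need a topological lemma. We write $\mathrm{Gr}_j(\r^m)$ for the Grassmannian of $j$-dimensional subspaces of $\r^m$. Part (i) is the fact underlying the center transversal theorem \cite{ZV}. Part (ii) is a version with boundary, which we use for noncompact fibers.

\begin{lemma}\label{lem:zero}
Let $1\le k\le n-1$.

(i) Any $k$ continuous sections of the bundle $\Pi\mapsto\Pi^\perp$ over $\mathrm{Gr}_k(\r^{n+1})$ have a common zero.

(ii) Let $\cD=\{(\Pi,v):\ \Pi\in\mathrm{Gr}_{k-1}(\r^n),\ v\in\Pi^\perp,\ |v|\le1\}$, and let $z_1,\dots,z_k$ be continuous sections of the bundle $(\Pi,v)\mapsto\Pi^\perp$ over $\cD$. Suppose that
\[
c=(\langle z_1,v\rangle,\dots,\langle z_k,v\rangle)\in\r^k
\]
does not vanish on $\partial\cD=\{|v|=1\}$. Then $z_1,\dots,z_k$ have a common zero.
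\end{lemma}

\begin{proof}
In both cases, $k$ sections form one section $z$ of a bundle whose rank $k(n-k+1)$ is the dimension of the base. If $z$ does not vanish on the boundary, let $\#z\in\mathbb Z_2$ be the parity of the number of zeros of a transverse approximation of $z$. Given two such sections, $\#z-\#z'$ is the parity of the number of zeros of a transverse homotopy between their boundary values. In particular $\#z$ does not depend on $z$ when the base is closed. It suffices to prove that $\#z=1$.

Let $e_1,e_2,\dots$ be the standard basis. For a $j$-dimensional subspace $\Pi$, let $\varsigma_j(\Pi)$ be the $j$-tuple of the projections of $e_1,\dots,e_j$ onto $\Pi^\perp$. This section vanishes only at $\Pi=\r^j$. The zero is transverse: if $\Pi$ is the graph of a linear map $F$ on $\r^j$, then $\varsigma_j(\Pi)=-F+O(|F|^2)$. This proves (i).

For (ii), the section $z'=(\varsigma_{k-1}(\Pi),v)$ has a single zero, which is transverse. Its associated map $c'$ has last component $1$ on $\partial\cD$. We show that $\#z=\#z'$.

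Along $\partial\cD$ we split $\Pi^\perp=\r v\oplus(\Pi\oplus\r v)^\perp$. The first components of $z$ and $z'$ are $c$ and $c'$, which never vanish. So, without creating zeros, we may make $c$ smooth and deform both second components to $\varsigma_k(\Pi\oplus\r v)$. The map $(\Pi,v)\mapsto\Pi\oplus\r v$ is a submersion onto $\mathrm{Gr}_k(\r^n)$. Hence the second component vanishes transversally, exactly along the sphere
\[
S=\{(v^\perp\cap\r^k,v):\ v\in\r^k,\ |v|=1\}.
\]
Join $c$ to $c'$ by a smooth homotopy of maps $\partial\cD\to\r^k$ whose restriction to $S\times[0,1]$ has $0$ as a regular value. Then $\#z-\#z'$ is the parity of the number of zeros of this restriction. This equals $\deg_2(c|_S)-\deg_2(c'|_S)$, where $\deg_2$ is the parity of the number of preimages of a generic ray of $\r^k$.

Now the inclusion $S\to\partial\cD$ is homotopic, through the maps
\[
v\mapsto(v^\perp\cap\r^k,\ \cos t\,v+\sin t\,e_{k+1}),\qquad 0\le t\le\pi/2,
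\]
to a map which takes the same value at $v$ and $-v$. Since $c$ and $c'$ do not vanish on $\partial\cD$, both degrees are even.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $\psi:\Sigma\to B\times_fM$ be a compact CMC immersion, closed or capillary with support $\Gamma\times M$, where $B$, $\Gamma$ and $f$ are arbitrary.

(a) Suppose $M=\r^n,\s^n$ or $\h^n$, and that $\psi$ has index at most $k$, with $1\le k\le n-2$. Then there is a totally geodesic submanifold $P\subset M$ of dimension $k-1$ such that $\psi(\Sigma)$ is invariant under the group $O(n-k+1)$ of isometries of $M$ fixing $P$ pointwise.

(b) Suppose $M$ is a complex, quaternionic or octonionic hyperbolic space of real dimension at least $4$, and that $\psi$ has index at most one. Then $\psi(\Sigma)$ is invariant under the isotropy group of a point of $M$.

In particular, for all these fibers of dimension $n\ge3$, a stable immersion is rotationally invariant around $B\times\{p\}$ for some $p\in M$.
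\end{theorem}

\begin{proof}
In case (b) put $k=1$. Let $\varphi_1,\dots,\varphi_k$ be the first $k$ eigenfunctions of the index form. By hypothesis,
\begin{equation}\label{nonneg}
\I(u,u)\ge0\quad\text{whenever}\quad\int_\Sigma u\varphi_1=\dots=\int_\Sigma u\varphi_k=0 .
\end{equation}
For each axis $P$, define $z_j(P)\in E_P$ by
\[
\langle z_j(P),a\rangle=\int_\Sigma w_a\varphi_j,\qquad a\in E_P,\quad j=1,\dots,k .
\]
The fields $X_a$ are continuous, and their construction commutes with the isometries of $M$. So $z_j$ depends continuously on $P$. We claim that $z_1,\dots,z_k$ all vanish at some axis.

If $M=\s^n$, the axes are parametrized by $\mathrm{Gr}_k(\r^{n+1})$, and the claim is Lemma \ref{lem:zero}(i).

If $M$ is noncompact, take $o$ and $R$ as in Proposition \ref{prop:trace}(ii), and identify $T_oM$ with $\r^n$. For $(\Pi,v)\in\cD$, let $P$ be the image of $\exp_o\Pi$ under the translation from $o$ to $\exp_o(Rv)$ along the geodesic joining them. The differential of this translation identifies $\Pi^\perp$ with $E_P$. When $|v|=1$, the axis $P$ is at distance $R$ from $o$, and $\omega(o)=-v$. Hence $\I(w_v,w_v)<0$, and by \eqref{nonneg} the numbers $\langle z_j,v\rangle$ are not all zero. The claim follows from Lemma \ref{lem:zero}(ii).

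For the axis so obtained, every $w_a$ satisfies the constraints in \eqref{nonneg}. Proposition \ref{prop:trace}(i) then gives
\[
0\le\sum_a\I(w_a,w_a)\le-\int_\Sigma|\eta|^4 .
\]
So $\eta=0$ away from $B\times P$. The Killing fields generating $K_P$ vanish on $B\times P$, so they are tangent to $\Sigma$ everywhere. They are also tangent to $\cS$, which is transverse to $\Sigma$ along $\partial\Sigma$, and hence they are tangent to $\partial\Sigma$. As $\Sigma$ is compact, they integrate to an action on $\Sigma$ of the universal covering group $\widetilde K_P$, for which $\psi$ is equivariant. Thus $\psi(\Sigma)$ is invariant under $K_P$. The full group of isometries fixing $P$ has the same orbits as $K_P$, and the theorem follows.
\end{proof}

\begin{remark}\label{rem:sharp}
The group in (a) cannot be enlarged. Take $k$ disjoint unit spheres in $\r^n\times\r$ whose centers project to affinely independent points of $\r^n$. Their union has index $k$, and the largest connected group of isometries of $\r^n$ preserving it is $SO(n-k+1)$. Also, the theorem does not extend to all two-point homogeneous fibers. The minimal Clifford hypersurfaces of $\r P^n$ have index one \cite{CRR} and are not geodesic spheres.
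\end{remark}

Since the base is arbitrary, the theorem can be applied to each factor of a product in turn. For isoperimetric regions in products of real hyperbolic and Euclidean spaces, the symmetry below was obtained by Hsiang and Hsiang \cite{HH}.

\begin{corollary}\label{cor:products}
Let $M_1,\dots,M_j$ be Euclidean spaces, round spheres or rank one symmetric spaces of noncompact type, each of dimension at least $3$. A closed immersed stable CMC hypersurface in $M_1\times\dots\times M_j$ is invariant under the product of the isotropy groups of some points $p_i\in M_i$.
\end{corollary}

\section{Stable capillary hypersurfaces in slabs}\label{sec:slabs}

From now on $k=1$, and $r$ denotes the distance to a point $p\in M$. The axis is $P=\{p\}$, or $P=\{\pm p\}$ if $M=\s^n$. Stability gives more than symmetry.

\begin{theorem}\label{thm:graph}
Let $M$ be as in Section \ref{sec:prelim}, and let $\psi:\Sigma\to B\times_fM$ be a connected capillary immersion which is stable or, more generally, of index at most one. Then one of the following holds.

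(i) $M=\s^n$ and $\psi(\Sigma)$ is a union of fibers $\{b\}\times\s^n$.

(ii) The immersion is rotationally invariant around $B\times\{p\}$ for some $p\in M$. Away from $B\times P$ it is locally a radial graph $\{r=R(b)\}$ over $B$.

If $B$ is an interval, then $\psi$ is an embedding. In case (i) its image is a slice. In case (ii),
\[
\psi(\Sigma)=\{(t,x):\ t_0\le t\le t_1,\ r(x)=R(t)\}
\]
for some function $R$, and each of the two ends is either a component of $\partial\Sigma$ or an interior point lying on $B\times P$.
\end{theorem}

\begin{proof}
Take $p$ from Theorem \ref{thm:main}. Let $\Sigma^\circ$ be the complement of $\psi^{-1}(B\times P)$. On $\Sigma^\circ$ we have $\xi=\zeta\nabla r$, where the function $\zeta$ is invariant under $\widetilde K_P$. A point outside $\Sigma^\circ$ is fixed by $\widetilde K_P$. So the normal at that point is fixed by $K_P$, and $\xi=0$ there.

If $\zeta\equiv0$, all Killing fields of $M$ are tangent to $\Sigma$. Then $\psi(\Sigma)$ is a union of fibers, so $M$ is compact and (i) holds. Suppose now that $\zeta\not\equiv0$.

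For $a\in T_pM$, let $Y_a$ be the Killing field of $M$ with $Y_a(p)=a$ and $\nabla Y_a(p)=0$. The function $g(Y_a,\nabla r)$ is constant along the geodesics issuing from $p$, so it equals $\omega_a$. Hence
\[
u_a:=\langle Y_a,N\rangle=f\,\zeta\,\omega_a\quad\text{on }\Sigma^\circ,
\]
and $u_a=0$ elsewhere. For $a\neq0$ this is an eigenfunction with eigenvalue $0$. As the index is at most one, Courant's theorem shows that $u_a$ has at most two nodal domains. Each component of $\{\zeta\ne0\}$ is invariant under $\widetilde K_P$, so $u_a$ takes both signs on it. There is therefore only one such component, and we may assume $\zeta\ge0$.

Suppose $\zeta(x)=0$ for some $x\in\Sigma^\circ$, and take $a=\omega(x)$. Then $u_a\ge0$ near $x$ and $u_a(x)=0$. If $x\in\partial\Sigma$, we also have $\partial u_a/\partial\nu=qu_a=0$ at $x$. By the strong maximum principle or the boundary point lemma, $u_a$ vanishes near $x$. By unique continuation \cite{Ar} it vanishes identically, which is a contradiction. So $\zeta>0$ on $\Sigma^\circ$. This proves (ii), and shows that $\Sigma^\circ$ is connected.

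Let $B$ be an interval with coordinate $t$. In case (i), $N=\pm\partial_t$, so $\partial\Sigma$ is empty. Then $\psi$ is a covering of a simply connected slice, and so an embedding.

In case (ii), each orbit of $\widetilde K_P$ in $\Sigma^\circ$ covers a sphere $\s^{n-1}$, and is therefore mapped diffeomorphically onto it. Hence $\Sigma^\circ=\Lambda\times\s^{n-1}$, where the profile $\Lambda$ is a connected curve immersed in the $(t,r)$-plane. Since $\zeta>0$, the function $t$ has no critical point on $\Lambda$. So $\Lambda$ is an interval on which $t$ is injective. At a point outside $\Sigma^\circ$ the normal is $\pm\partial_t$. Such a point is thus interior, and near it $\Sigma$ is a rotationally invariant graph over a ball of $M$. These points therefore correspond one to one to the open ends of $\Lambda$. The two ends of $\Lambda$ lie at different heights, so $\psi$ is injective.
\end{proof}

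In a product $M\times\r$ the profile satisfies a first order equation. Let $\alpha(r)$ and $v(r)$ be the area and the volume of the geodesic ball of radius $r$ in $M$, and set $\kappa=\alpha'/\alpha$. Parametrize the profile by arc length, with $(\dot r,\dot t)=(\cos\phi,\sin\phi)$. Up to the choice of normal, the mean curvature equation is $\dot\phi+\kappa(r)\sin\phi=\mu$, where $\mu=nH$. It follows that $\alpha(r)\sin\phi-\mu v(r)$ is constant. So a profile which reaches $r=0$ satisfies
\begin{equation}\label{flux}
\sin\phi=\mu\,y(r),\qquad\text{where } y=v/\alpha .
\end{equation}
For $M=\r^n$ we have $y=r/n$, and such a profile is an arc of a circle or is horizontal. Calling any rotational CMC hypersurface of $\r^{n+1}$ a Delaunay hypersurface, we obtain the following.

\begin{corollary}\label{cor:slab}
Let $n\ge3$, and let $\psi:\Sigma\to\r^{n+1}$ be a connected stable capillary immersion with nonempty boundary, supported by two parallel hyperplanes. The contact angle may vary from one boundary component to another. Then $\psi$ is an embedding. Its image is either a spherical cap, or a piece of a Delaunay hypersurface bounded by two coaxial round spheres, one in each hyperplane. In particular, if the whole boundary lies in one hyperplane, the image is a spherical cap.
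\end{corollary}

Theorem \ref{thm:graph} applies in the same way, for $n\ge3$, to the region between two concentric spheres in a space form of dimension $n+1$. It also applies to the regions between two parallel horospheres and between two equidistant hypersurfaces of a hyperplane in
\[
\h^{n+1}=\r\times_{e^t}\r^n=\r\times_{\cosh t}\h^n .
\]
In each of these regions, a connected stable capillary hypersurface is embedded and rotationally invariant.

\section{Stable closed CMC hypersurfaces in a product $M\times\r$}\label{sec:closed}

By a {\it rotational sphere} in $M\times\r$ we mean an embedded rotational CMC hypersurface whose profile has both ends on the same line $\{p\}\times\r$. For $M=\h^n$, their stability was proved in \cite{LEN}.

\begin{theorem}\label{thm:closed}
Let $n\ge3$.

(i) A closed connected stable CMC hypersurface immersed in $\s^n\times\r$ is a slice or a rotational sphere.

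(ii) Let $M$ be a rank one symmetric space of noncompact type and dimension $n$. A closed connected CMC hypersurface immersed in $M\times\r$ is stable if and only if it is a rotational sphere. Up to congruence, there is exactly one such sphere for each $H>h/n$, and there are no others.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:graph}, a stable hypersurface is a slice of $\s^n\times\r$, or else it is embedded and rotational with both ends of its profile on $P\times\r$. If $M=\s^n$ and the profile joined $r=0$ to $r=\pi$, the identity $\alpha\sin\phi=\mu v$ would give $\mu=0$. Then $\sin\phi\equiv0$, and the hypersurface would be a slice. This proves (i) and the ``only if'' part of (ii).

Let now $M$ be as in (ii). We first describe the rotational spheres. The function $\kappa=m_1\coth r+2m_2\coth2r$ is convex and decreases to $h$. Using this, and then the fact that $\alpha$ is increasing, we get
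\begin{equation}\label{y}
y'=1-\kappa y=\frac1{\alpha}\int_0^r(\kappa(s)-\kappa(r))\,\alpha(s)\,ds\ \ge\ -\frac{\kappa'}{\alpha}\int_0^rv(s)\,ds\ >\ -\frac{\kappa'y^2}2\ >\ 0 .
\end{equation}
So $y$ increases from $0$ to $1/h$. We may take $\mu\ge0$. By \eqref{flux}, a profile leaving the axis satisfies $\dot\phi=\mu y'(r)$, and it returns to the axis if and only if $\mu>h$. In that case it is parametrized by $\phi\in[0,\pi]$, with
\[
r=y^{-1}(\sin\phi/\mu),\qquad dt/d\phi=(y/y')(r).
\]
This gives a smooth family of rotational spheres $\Sigma_\mu$, $\mu>h$, enclosing the volume
\[
V(\mu)=\int_0^\pi\frac{vy}{y'}(r)\,d\phi .
\]
By \eqref{y}, $(\log(vy/y'))'=2/y+\kappa'y/y'>0$. For fixed $\phi$, the radius $r$ decreases as $\mu$ increases. Therefore $V'(\mu)<0$.

Next we show that $\Sigma_\mu$ has index at most one. A function on $\Sigma_\mu$ is the sum of an invariant function and a function with zero mean on each orbit, and these two parts are orthogonal for $\I$. The function $\langle N,\partial_t\rangle$ lies in the kernel of $L$ and vanishes only on the equator $\phi=\pi/2$. So $\I\ge0$ on the invariant functions vanishing on the equator, which form a subspace of codimension one among the invariant functions.

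For the other part, recall that the Laplacian along the Hopf fibers commutes with the Laplacian of $\s^d$ \cite{BB}, where now $d=n-1$. A spherical harmonic of degree $j\ge1$ has eigenvalue $j(j+d-1)$. Its restriction to a fiber is a polynomial of degree at most $j$, so the vertical eigenvalues which occur are at most $j(j+m_2-1)$. Hence a function $u$ of zero mean on $\s^d$ satisfies $\int|\nabla^{\cH}u|^2\ge m_1\int u^2$ and $\int|\nabla u|^2\ge d\int u^2$. Since $s_1\le s_2$, it follows that
\[
\int_{\s^d}\Big(\frac{|\nabla^{\cH}u|^2}{s_1^2}+\frac{|\nabla^{\cV}u|^2}{s_2^2}\Big)\ge\Big(\frac{m_1}{s_1^2}+\frac{m_2}{s_2^2}\Big)\int_{\s^d}u^2,
\]
with equality for the functions $\omega_a$. Thus, on functions with zero mean on each orbit, $\I$ is bounded below by the average over $\s^d$ of the one-dimensional form which corresponds to products of $\omega_a$ with a function on the profile. That form is nonnegative, because $L(\sin\phi\;\omega_a)=0$ and $\sin\phi>0$ on the open profile. Here we use that the two poles have zero capacity. So the index is at most one.

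We conclude as in Koiso's criterion \cite{Ko}. The outward normal speed $u_0$ of the family $\Sigma_\mu$ satisfies $Lu_0=-1$. Hence $\I(u_0,u)=\int u$ for every $u$, and in particular $\I(u_0,u_0)=V'(\mu)<0$. A function $u$ with $\int u=0$ and $\I(u,u)<0$ would span with $u_0$ a plane on which $\I$ is negative definite. This is impossible, so $\Sigma_\mu$ is stable.
\end{proof}

\begin{remark}
In \cite{LEN} it is shown that the rotational spheres of $\s^n\times\r$ are stable for large $H$ and unstable for small $H$, so the converse of (i) fails. In $M\times\s^1$, with a circle of any length, the proof of Theorem \ref{thm:graph} shows that a closed connected stable hypersurface which is not a slice has as its profile either an interval or a circle covering $\s^1$. In the first case it lifts to a rotational sphere in $M\times\r$. In the second it is the projection of a hypersurface $\{r=R(t)\}$ with $R$ periodic.
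\end{remark}

\end{document}
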